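\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tK}{{\widetilde K}}
\newcommand{\tB}{{\widetilde B}}
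\newcommand{\on}{\operatorname}
\newcommand{\IC}{\on{IC}}
\newcommand{\Sol}{\on{Sol}}
\newcommand{\tr}{\on{tr}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\inv}{{\mathbin{/\mkern-4mu/}}}

\begin{document}

\title[Character sheaves: arbitrary gradings]{Character Sheaves for Graded Lie Algebras: Arbitrary Gradings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the character sheaves of full support on every cyclically graded simple Lie algebra, with no stability hypothesis. They correspond to the finite dimensional simple modules of a Hecke algebra. Its relations are given in all types by one closed formula, a sum over distinguished nilpotent orbits. In particular we obtain the full support cuspidal character sheaves for the unstable gradings of exceptional type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine the character sheaves of full support for an arbitrary $\bZ/m\bZ$-graded simple Lie algebra. They are parametrized by simple modules of a Hecke algebra, and our main result is a formula for the relations of this algebra which holds for every grading.

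Let $G$ be an almost simple simply connected complex group and let $\theta$ be an automorphism of order $m$, with grading $\fg=\bigoplus_{i\in\bZ/m\bZ}\fg_i$ and $K=G^\theta$. A character sheaf is a simple $K$-equivariant perverse sheaf on $\fg_1$ whose singular support is nilpotent. We fix a Cartan subspace $\fa\subset\fg_1$, with little Weyl group $W$. The rank of the grading is $\dim\fa$.

Vilonen and Xue~\cite{VX1} studied stable gradings, those for which $Z_K(\fa)$ is finite. Using the nearby cycle sheaves of~\cite{GVX}, which go back to Grinberg~\cite{Gr}, they constructed full support character sheaves from Hecke algebras of complex reflection groups. Each Hecke relation is a polynomial $R$ attached to a grading of rank one. They computed $R$ in the Coxeter and twisted Coxeter cases, which suffices for stable gradings of classical type, and doubted that it could be computed in general.

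Liu, Tsai, Vilonen and Xue~\cite{LTVX} then proved the conjecture of~\cite{VX1} that these are all the cuspidal character sheaves of a stable grading. For any grading they showed that the cuspidal character sheaves come from certain local systems $\cM_\chi$, constructed by nearby cycles but not computed there. The gradings with cuspidal character sheaves, and the supports of these sheaves, were classified in~\cite{LVX}; in most cases the support is full. The $\cM_\chi$ have been computed case by case, for further classical gradings in~\cite{VX2,X1} and for the stable exceptional gradings by Xue~\cite{X2}, who defers the unstable exceptional gradings to a sequel.

We treat all gradings at once, and all full support character sheaves, cuspidal or not. Such a sheaf is of the form $\IC(\fg_1^\circ,\cE)$ for a local system $\cE$ on the generic stratum $\fg_1^\circ$. We first show that the singular support of $\IC(\fg_1^\circ,\cE)$ is nilpotent as soon as it is so in codimension one on $\fa/W$. This leaves one polynomial relation for each wall in $\fa$ and each type of local monodromy. We then show that, up to a substitution $x\mapsto x^k$, these polynomials are those of rank one gradings whose generic stabilizer is finite. Such gradings need not be stable.

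For such a grading let $n$ be the degree of the basic invariant, and let $\Gamma$ be the generic stabilizer in $K\times\bG_m$, where $t\in\bG_m$ acts by $t^{-2}$. There is a polynomial $R_\sigma$ of degree $n$ for each irreducible representation $\sigma$ of $\Gamma$. With $\zeta=e^{\pi\mathbf i/n}$, the power sums of its roots are
\begin{equation}\label{intro formula}
\sum_{R_\sigma(c)=0}c^{\,k}\ =\ \frac1{\dim\sigma}\sum_O r_O\,\varphi_O(\zeta^k)\,\tr\sigma\big(\lambda_O(\zeta^k)\big),
\end{equation}
where
\begin{equation}\label{r and phi}
r_O=\frac{|\Gamma|}{|A_O|}\,\frac{\prod_jp_j}{\prod_iq_i},\qquad
\varphi_O(t)=(t^{-2n}-1)\,\frac{\prod_j(1-t^{p_j})}{\prod_i(t^{-q_i}-1)}.
\end{equation}
Here $O$ runs over the distinguished nilpotent orbits. If $(x,h,y)$ is an $\mathfrak{sl}_2$-triple for $O$, then $A_O$ is its centralizer in $K$, $\lambda_O(t)=(t^h,t)$, and the $p_j$ and the $q_i-2$ are the eigenvalues of $h$ on the centralizers $\fg_0^x$ and $\fg_{-1}^x$. The precise statements are Theorems~\ref{thm formula} and~\ref{thm main}. Together with~\cite{LTVX,LVX} they determine the $\cM_\chi$ and the cuspidal character sheaves whenever $\dim\fg_1-\dim\fg_0=\dim\fa>0$. We do not treat character sheaves of smaller support; see Remark~\ref{rem limits}.

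We work with $\cD$-modules and their $K$-types. The link between Hecke relations and $b$-functions is used in~\cite{VX2,X2} and, for radial parts, in~\cite{BLNS}. The system of equations in section~\ref{sec formula} is a twisted form of the one in~\cite{HK,BNS}. The codimension one argument follows an idea of Losev~\cite{Lo} for Cherednik algebras, and the closed orbit in subsection~\ref{ssec torus} is borrowed from Gyoja~\cite{Gy}. Reading off $b$-functions from the orbits goes back to the microlocal calculus of~\cite{SKKO}, and the products $r_O$ have the shape of the formal degrees in~\cite{HO}. We have not found formula~\eqref{intro formula} in the literature.

The paper is organized as follows. Section 2 fixes notation and defines the polynomials $R$. Section 3 contains the reduction to rank one, and section 4 the reduction to finite stabilizers. We prove the closed formula in section 5 and evaluate it in examples in section 6. In section 7 we deduce the classification.

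\section{Preliminaries}

\subsection{Gradings}
Since we will pass to subquotients, we allow $G$ to be any connected reductive group with $\theta^m=1$, and we put $K=(G^\theta)^0$. We identify $\fg_1^*$ with $\fg_{-1}$. We use freely the results of Vinberg~\cite{Vin}: the Jordan decomposition in $\fg_1$, the conjugacy of Cartan subspaces, the finiteness of the number of nilpotent orbits, and the fact that $\fc=\fg_1\inv K=\fa/W$ is an affine space.

Let $L=Z_G(\fa)$, $L_0=(L^\theta)^0$ and $U=[\fl,\fl]\cap\fg_1$. Then $\fl_1=\fa\oplus U$. Both $U$ and $U^*=[\fl,\fl]\cap\fg_{-1}$ consist of nilpotent elements, so $L_0$ has an open orbit $U^\circ$ in $U$. A \emph{wall} is the kernel of a nonzero weight of $\fa$ on $\fg$. Let $\fa^\circ$ be the complement of the walls, and put
\[
\fg_1^\circ=K\cdot(\fa^\circ+U^\circ).
\]
This is a dense open subset of $\fg_1$.

The nilpotent orbits in $\fg_1$, and likewise those in $\fg_{-1}$, are in bijection with the $K$-classes of $\mathfrak{sl}_2$-triples $(x,h,y)\in\fg_1\times\fg_0\times\fg_{-1}$, where $[h,x]=2x$. An orbit is \emph{distinguished} if the centralizer of its triple in $K$ is finite, that is, if $0$ is not an eigenvalue of $h$ on $\fg_0^x$.

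\subsection{Admissible sheaves}
We identify perverse sheaves with regular holonomic algebraic $\cD$-modules, a connection corresponding to its flat sections. The singular support of a coherent $K$-equivariant $\cD$-module $M$ on $\fg_1$ consists of pairs $(x,y)\in\fg_1\times\fg_{-1}$ with $[x,y]=0$. We call $M$ \emph{admissible} if $y$ is nilpotent for all these pairs. For a finite dimensional $K$-module $E$ we write
\[
M^E=(\Gamma(\fg_1,M)\otimes E)^K .
\]

\begin{lemma}\label{lem finite}
Let $X\subset\fc$ be a principal open subset. Then $M$ is admissible over $X$ if and only if $\bC[X]\otimes_{\bC[\fc]}M^E$ is finitely generated over $\bC[X]$ for every $E$.
\end{lemma}
\begin{proof}
Let $I$ be the space spanned by the $K$-invariant polynomials on $\fg_1\times\fg_{-1}$ that are homogeneous of positive degree in $y$. If $I$ vanishes at $(x,y)$ then $y$ is nilpotent. Conversely, let $y$ be nilpotent and $[x,y]=0$. The Jacobson--Morozov cocharacter of $y$ has positive weight on $y$ and nonnegative weights on $\fg^y$. It contracts $(x,y)$ to a point $(x_0,0)$, so $I$ vanishes at $(x,y)$.

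Restrict $M$ to the preimage of $X$ and choose a $K$-stable good filtration. Then $M$ is admissible if and only if $I$ acts nilpotently on $\on{gr}M$, or equivalently on each $\on{gr}M^E$. By Hilbert's theorem $\on{gr}M^E$ is finitely generated over the ring generated by $\bC[X]$ and $I$. So $I$ acts nilpotently on it if and only if it lives in finitely many degrees. This happens if and only if $M^E$ is finitely generated over $\bC[X]$.
\end{proof}

We use the following standard facts about the Fourier transform~\cite{Br,HK,KS}. On conic perverse sheaves the transform of $\cD$-modules agrees with the topological one, and a conic sheaf is admissible exactly when its transform has nilpotent support. Restriction along a $\theta$-stable parabolic subalgebra commutes with the Fourier transform and preserves nilpotent supports~\cite[\S1.4]{LTVX}. Hence the perverse cohomology sheaves of the restriction of an admissible sheaf are admissible.

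\subsection{Local systems in rank one}\label{ssec rank one}
Suppose that $\dim\fa=1$ and write $V=\fg_1$. Then $\bC[V]^K=\bC[f]$ and $\bC[V^*]^K=\bC[f^\vee]$, with $f$ and $f^\vee$ homogeneous of the same degree $n$. The group $\tK=K\times\bG_m$ acts on $V$ by $(k,t)v=t^{-2}kv$, with finitely many orbits. Let $\Omega$ be the open one. The fibers of $f:\Omega\to\bC^*$ are single $K$-orbits, so $f$ induces a surjection $\deg:\pi_1^K(\Omega)\to\bZ$ with finite kernel. Scaling defines a central element $z$ of degree $n$.

All local systems on $\Omega$ will be $K$-equivariant. Let $\cL_c$ and $J_k$ be the pullbacks under $f$ of the local systems on $\bC^*$ whose monodromies are the scalar $c$ and the unipotent Jordan block of size $k$. Given a representation of $\pi_1^K(\Omega)$, let $u$ be the unipotent part of the action of $z$. The modified action $g\mapsto g\,u^{-\deg(g)/n}$ is semisimple, because $\langle z\rangle$ has finite index. It follows that every local system is a direct sum of local systems $\cE\otimes J_k$ with $\cE$ irreducible, and that the subobjects of $\cE\otimes J_k$ are the $\cE\otimes J_i$ with $i\le k$. Up to twists by the $\cL_c$ there are finitely many irreducible $\cE$, and each has a $\tK$-equivariant twist.

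We call a local system admissible if its IC extension to $V$ is admissible. This property passes to subquotients and direct sums. For irreducible $\cE$ we put
\begin{equation}\label{def R}
\begin{gathered}
e(\cE)=\sup\{k\ge0\mid \cE\otimes J_k\text{ is admissible}\},\\
R_\cE(x)=\prod_{c\in\bC^*}(x-c)^{e(\cE\otimes\cL_c)}.
\end{gathered}
\end{equation}
We will see in Proposition~\ref{prop radial} that $R_\cE$ is a polynomial of degree $n$.

\section{Reduction to rank one}\label{sec codim one}

Let $a\in\fg_1$ be semisimple and $\fg'=\fg^a$. At the points $x\in\fg'_1$ where $\on{ad}x$ is invertible on $\fg/\fg'$, the action map $K\times\fg'_1\to\fg_1$ is smooth. Near such a point, restriction of equivariant sheaves to $\fg'_1$ commutes with IC extension, up to shift. It also leaves the singular support over $x$ unchanged, since this lies in $\fg^x_{-1}\subset\fg'_{-1}$.

Let $H$ be a wall, let $G_H$ be the derived group of $Z_G(H)$, and put $K_H=(G_H^\theta)^0$ and $V_H=\on{Lie}(G_H)\cap\fg_1$. This is a grading of rank one; let $f_H$ and $\Omega_H$ be as in subsection~\ref{ssec rank one}. If $a\in H$ lies on no other wall, then $\fg_1^a=H\oplus V_H$. For $a'\in H$ near $a$ and $v\in V_H$ with $f_H(v)$ small, the Jordan decomposition shows that $a'+v\in\fg_1^\circ$ if and only if $v\in\Omega_H$. We obtain a homomorphism, well defined up to conjugacy,
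\begin{equation}\label{local braid}
\tB_H:=\pi_1^{K_H}(\Omega_H)\longrightarrow\tB:=\pi_1^K(\fg_1^\circ).
\end{equation}
We write $\cE_H$ for the pullback to $\tB_H$ of a representation $\cE$ of $\tB$.

\begin{theorem}\label{thm codim one}
Every admissible perverse sheaf is a shifted local system on $\fg_1^\circ$. For an equivariant local system $\cE$ on $\fg_1^\circ$, the sheaf $\IC(\fg_1^\circ,\cE)$ is admissible if and only if $\cE_H$ is admissible for every wall $H$.
\end{theorem}
\begin{proof}
Let $a\in\fa^\circ$ and $u\in U^\circ$. A nilpotent $y\in\fg_{-1}$ commuting with $a+u$ lies in $U^*$ and is orthogonal to $[\fl_0,u]=U$. So $y=0$, which proves the first claim.

Let $M=\IC(\fg_1^\circ,\cE)$. Its restriction to $\fa^\circ+U$ is locally constant in the direction of $\fa$. The singular covectors there lie in $U^*$, so $M$ is always admissible over $\fa^\circ/W$. Now let $a$ lie on a single wall $H$. Near $a+f_H^{-1}(0)$, the restriction of $M$ to $H\oplus V_H$ is the pullback of the conic sheaf $\IC(\Omega_H,\cE_H)$. So $M$ is admissible over a neighborhood of the image of $a$ if and only if $\cE_H$ is admissible. This proves the necessity of the condition.

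Suppose that all $\cE_H$ are admissible. Then $M$ is admissible over $\fc-Z$, where $Z$ is the image of the pairwise intersections of the walls and has codimension at least two. By Lemma~\ref{lem finite}, $M^E$ has a finitely generated submodule $M_0$ which agrees with it on $\fc-Z$. As $M$ is a minimal extension, $M^E$ is torsion free over $\bC[\fc]$. It therefore lies in the intersection of the localizations of $M_0$ at the primes of height one. This intersection is the double dual of $M_0$, which is finitely generated. By Lemma~\ref{lem finite} again, $M$ is admissible.
\end{proof}

\section{Rank 1 gradings: reduction to finite stabilizers}

In this section we use the notation of subsection~\ref{ssec rank one}. Let $\delta\in\bC[V]$ define the union of the hypersurfaces contained in $V-\Omega$, and let $\eta$ be the character of $K$ for which $\delta\in(\bC[V]\otimes\eta)^K$. The complement of $\Omega$ in the affine variety $V_\delta=\{\delta\ne0\}$ has codimension at least two. So local systems on $\Omega$ extend to $V_\delta$, and we regard them as $\cD$-modules on $V$ by direct image. Let $\eu$ be the Euler vector field and let $\Delta=f^\vee(\partial)$.

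\subsection{The radial operator}
Let $\cE$ be irreducible. Then $\cE^E$ is a finitely generated $\bC[f^{\pm1}]$-module. It is the direct sum of the eigenspaces $\cE^E_d$ of $\eu$, which are finite dimensional. We realize $\cE\otimes J_k$ as the polynomials of degree less than $k$ in $\cE\otimes\bC[\log f]$. Note that $\cE f^s=\cE\otimes\cL_c$ for $c=e^{-2\pi\mathbf is}$. Put
\[
b_d(\cE,E)=\dim\ker\big(\Delta:\cE^E_d[\log f]\to\cE^E_{d-n}[\log f]\big).
\]

\begin{prop}\label{prop radial}
The polynomial $R_\cE$ has degree $n$. Moreover, let $E_0$ be a $K$-module and $E=E_0\otimes\eta^N$ with $N$ sufficiently large. Then for all irreducible $\cE$ and all $d$,
\begin{equation}\label{count}
\sum_{j\in\bZ}b_{d+jn}(\cE,E)=e(\cE)\dim\cE^E_d .
\end{equation}
\end{prop}
\begin{proof}
For the moment let $E$ be arbitrary. For $\phi\in\cE_d^E$ we have $f\Delta(\phi f^s)=(B(s)\phi)f^s$, where $B(s)\in\on{End}(\cE^E_d)[s]$ has degree $n$ and leading coefficient the constant $f^\vee(df)/f^{n-1}$. This constant is nonzero. Indeed, in coordinates that are unitary for a maximal compact subgroup of $K$ we may take $f^\vee=\bar f$, and at a maximum $v$ of $|f|$ on the unit sphere $df(v)$ is a nonzero multiple of $\bar v$.

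On $\cE^E_d[\log f]$ the operator $f\Delta$ is $B(\partial/\partial\log f)$. By the Smith normal form over $\bC[[s]]$ it is surjective, and $b_d(\cE,E)$ is the order of $\det B(s)$ at $s=0$. Replacing $\cE$ by $\cE f^s$ translates $B$, so
\begin{equation}\label{total}
\sum_{s\in\bC}b_{d+ns}(\cE f^s,E)=n\dim\cE^E_d .
\end{equation}
By surjectivity, the left side of~\eqref{count} is the dimension of the space $Z$ of vectors in $\cE^E_{d+jn}[\log f]$ killed by a power of $\Delta$, for any large $j$.

Let $\phi\in Z$ have degree $k-1$ in $\log f$. Its components generate an equivariant $\cD$-submodule of $\cE\otimes J_k$ on whose singular support $f^\vee$ vanishes. On $\Omega$ this submodule is not contained in $\cE\otimes J_{k-1}$, so it is all of $\cE\otimes J_k$. Thus $k\le e(\cE)$, and the inequality $\le$ holds in~\eqref{count} for every $E$.

Conversely, let $M=\IC(\Omega,\cE\otimes J_k)$ be admissible. By Lemma~\ref{lem finite} the real parts of the degrees in $M^E$ are bounded below, so $\Delta$ is locally nilpotent on $M^E$. Multiplication by $\delta^N$ identifies $(\cE\otimes J_k)^{E_0}$ with $(\cE\otimes J_k)^E$, where $E=E_0\otimes\eta^N$. Since $M[\delta^{-1}]=\cE\otimes J_k$, for large $N$ it takes a finite set of homogeneous generators over $\bC[f^{\pm1}]$ into $M^E$. Then $M^E$ contains $(\cE\otimes J_k)^E$ in all large degrees, and the left side of~\eqref{count} is at least $k\dim\cE_d^E$.

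Insert these bounds in~\eqref{total}, choosing $E_0$ and $d$ with $\cE^E_d\neq0$. The upper bound gives $\sum_ce(\cE\otimes\cL_c)\ge n$. The lower bound, applied to finitely many twists at a time, gives $\sum_ce(\cE\otimes\cL_c)\le n$. In particular $e(\cE)$ is finite and is nonzero for only finitely many $\cE$. So one $N$ serves for all $\cE$, and~\eqref{count} follows.
\end{proof}

\subsection{Fixed points of a torus}\label{ssec torus}
The group $\tK$ has a unique closed orbit $\tK v_0$ in $V_\delta$. The stabilizer $Q$ of $v_0$ is reductive, and $Q^0\subset K$ because $f(v_0)\ne0$. Let $S$ be a maximal torus of $Q$ and put
\[
G'=Z_G(S)/S,\qquad K'=Z_K(S)/S,\qquad V'=V^S .
\]
We mark the objects attached to $(G',\theta)$ with a prime.

\begin{theorem}\label{thm torus}
The grading of $G'$ has rank one, its open $\tK'$-orbit is $\Omega'=V_\delta\cap V'$, and the stabilizers on $\Omega'$ are finite. If $\cE$ is irreducible and $\cE'$ is an irreducible constituent of $\cE|_{\Omega'}$, then
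\[
R_\cE(x)=R_{\cE'}(x^{n/n'}).
\]
\end{theorem}
\begin{proof}
By Luna's slice theorem~\cite{Lu}, $V_\delta\cong\tK\times^QY$ for a $Q$-module $Y$ whose only closed orbit is $0$. A vector fixed by a maximal torus has a closed orbit, so $Y^S=0$. Hence $V_\delta\cap V'=(\tK/Q)^S$. This variety is irreducible, and all $Z_\tK(S)$-orbits in it are open. So it is a single orbit, with stabilizer $Z_Q(S)$, which is finite modulo $S$. As $f|_{V'}\ne0$, the rank is one, and $f|_{V'}$ is a multiple of $(f')^{k}$ with $k=n/n'$.

A generic cocharacter of $S$ defines a $\theta$-stable parabolic subalgebra $\mathfrak p$ and a projection $\pi:\mathfrak p_1\to V'$. Since $\delta$ is $S$-invariant, $\delta=\delta\circ\pi$ on $\mathfrak p_1$. Thus $\pi^{-1}(\Omega')$ lies in $V_\delta$, where $\IC(\Omega,\cE\otimes J_j)$ is a shifted local system. The parabolic restriction $\pi_!(\IC(\Omega,\cE\otimes J_j)|_{\mathfrak p_1})$ is therefore a shift of $\cE|_{\Omega'}\otimes J'_j$ on $\Omega'$. So $\cE'\otimes J'_j$ is admissible if $\cE\otimes J_j$ is. Applying this to all twists gives
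\[
e(\cE\otimes\cL_c)\le e(\cE'\otimes\cL'_{c^k})\qquad(c\in\bC^*).
\]
By Proposition~\ref{prop radial} the sums of the two sides over $c$ are $n$ and $kn'=n$. Hence equality holds for every $c$.
\end{proof}

\subsection{Scalars on the nilpotent part}
In the next section we need the following condition, which is vacuous for stable gradings.
\begin{equation}\label{Z}
\text{The center of $L_0$ has a rational cocharacter $\nu$ of weight $2$ on $U$.}
\end{equation}

\begin{prop}\label{prop Z}
Let $G$ be almost simple, with a grading of any rank, and let $H$ be a wall. Then the grading $V_H'$ obtained from $V_H$ by Theorem~\ref{thm torus} satisfies~\eqref{Z}.
\end{prop}
\begin{proof}
Let $\fl'$ be the centralizer of a Cartan subspace of $V'_H$. Then $[\fl',\fl']$ is the derived algebra of a $\theta$-stable Levi subalgebra $\mathfrak m$ of $\fg$ whose center meets $\fg_1$ nontrivially. It has rank zero and finite generic stabilizers. If $\theta$ permutes $d$ of its simple factors cyclically, we may replace them by one factor $\fh$, graded by $\theta^d$. So $\fh$ is simple of rank zero with $\dim\fh_1=\dim\fh_0>0$, and we must find a central cocharacter acting on $\fh_1$ by nontrivial scalars. The order of this grading is $m/d$. It is at least $3$, since otherwise $\fh_1\neq0$ would contain nonzero semisimple elements.

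\emph{Classical types.} We use the description by quivers in~\cite[\S7]{Vin}; see also~\cite[\S3.2]{LVX}. In inner type $A$ we have a cyclic quiver. As the rank is zero, some vertex has dimension zero, and the cocharacter exists.

In the other cases we have a chain of vector spaces of dimensions $d_0,\dots,d_l$. At each end, either the group is $SO$ or $Sp$ in place of $GL$, or there is an extra summand $S^2$ or $\wedge^2$ in $\fh_1$. Give an end the sign $-1$ for $SO$ and $S^2$, and $+1$ for $Sp$ and $\wedge^2$. If $\epsilon$ and $\epsilon'$ are the two signs, then
\[
0=2(\dim\fh_0-\dim\fh_1)=\sum_i(d_i-d_{i+1})^2+\epsilon d_0+\epsilon'd_l .
\]
The cocharacter exists if some $d_i$ is zero, or if an end of type $\wedge^2$ has dimension one, because one of the linear equations for its weights is then absent. Suppose that all $d_i$ are positive. The rank is $\min d_i$ if $\epsilon=\epsilon'=-1$, and $\lfloor\min d_i/2\rfloor$ otherwise. So $\min d_i=1$ and, say, $\epsilon=1$. The right side above is then at least $(d_0-1)+(d_l-1)+d_0-d_l=2(d_0-1)$. Thus $d_0=1$, and this end has type $\wedge^2$.

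\emph{The remaining types.} Let $s_i$ be the Kac coordinates of $\fh$. The $\alpha_i$ with $s_i=0$ are the simple roots of $\fh_0$, and those with $s_i=1$ are the lowest weights of $\fh_1$~\cite[\S8.6]{Kac}. If some $s_i\ge2$, these roots are linearly independent and the cocharacter exists. We show that the case where all $s_i\leq1$ does not occur. For the seven such diagrams of type ${}^3D_4$, the pairs $(\dim\fh_0,\dim\fh_1)$ are
\[
(14,7),\ (6,4),\ (8,10),\ (4,3),\ (4,6),\ (4,3),\ (2,3).
\]
Since $\mathfrak m\ne\fg$, the only other types are $E_6$ and $E_7$. Then $d=1$, and $\theta$ has a primitive $m$-th root of unity, $m\ge3$, as an eigenvalue on the center of $\mathfrak m$. This forces $\fg=E_8$ and $\fh=E_6$. The stabilizer of $E_6$ in $W(E_8)$ is $W(E_6)\times W(A_2)\times\{\pm1\}$. So either $m=3$ and $\theta|_\fh$ is inner, or $m=6$ and $\theta|_\fh$ is outer. In the first case we would need $\dim\fh_0=26$, whereas $\dim\fh_0\in\{24,28,30,36,46\}$. In the second case the five diagrams give
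\[
(16,9),\ (22,9),\ (12,15),\ (14,13),\ (16,11).
\]
In none of these pairs are the two dimensions equal.
\end{proof}

\section{Rank 1 gradings: the closed formula}\label{sec formula}

In this section the grading has rank one, the stabilizer $\Gamma\subset\tK$ of a point $v\in\Omega$ is finite, and~\eqref{Z} holds. Then $\Omega$ is affine, so $\Omega=V_\delta$. Let $A=\Gamma\cap K$. The second projection identifies $\Gamma/A$ with $\mu_{2n}$. A representation $\sigma$ of $\Gamma$ gives a $\tK$-equivariant connection $\cE_\sigma$ on $\Omega$. The element $t\in\bG_m$ acts on sections of degree $d$ by $t^{2d}$, so
\begin{equation}\label{frobenius}
(\cE_\sigma)^E_d\cong(\sigma\otimes E\otimes t^{-2d})^\Gamma\qquad(2d\in\bZ).
\end{equation}

For $\gamma\in\Gamma$ the variety $\Omega^\gamma$ is irreducible and the $Z_\tK(\gamma)$-orbits in it are open, so it is a single orbit. It follows that elements of $\Gamma$ which are conjugate in $\tK$ are conjugate in $\Gamma$. We may therefore regard $\tr\sigma$ as a class function on $\tK$, equal to zero on the classes that do not meet $\Gamma$.

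Let $O=Ky\subset V^*$ be a nilpotent orbit, with triple $(x,h,y)$. The cocharacter $\lambda_O(t)=(t^h,t)$ of $\tK$ fixes $y$. Let $p_j\ge0$ and $q_i\ge2$ be as in the introduction. Then $\lambda_O$ has weights $-p_j$ on $\fz=\fg_0^y$, and weights $q_i$ on the normal space $Y=\fg_{-1}^x$ to $O$. Since $\dim V=\dim K+1$, we have $\dim Y=\dim\fz+1$. We define $\varphi_O$ by~\eqref{r and phi}; it vanishes unless $O$ is distinguished. For distinguished $O$ we define $r_O$ by~\eqref{r and phi}, and $\sum_O$ will denote the sum over these orbits.

\begin{theorem}\label{thm formula}
Each $\varphi_O$ is a Laurent polynomial. Let $\sigma$ be an irreducible representation of $\Gamma$, and define numbers $e_k$, $k\in\bZ/2n\bZ$, by
\begin{equation}\label{formula}
\frac1{\dim\sigma}\sum_Or_O\,\varphi_O(t)\,\tr\sigma(\lambda_O(t))=\sum_ke_kt^k\qquad(t\in\mu_{2n}).
\end{equation}
Then $R_\sigma:=R_{\cE_\sigma}$ is given by $R_\sigma(x)=\prod_k(x-e^{\pi\mathbf ik/n})^{e_k}$.
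\end{theorem}

We deduce this from a sharper statement. Let $\Sol(E)$ be the space of germs at $v$ of holomorphic $E$-valued functions that are infinitesimally $K$-equivariant and killed by $\Delta$. Let $\Sol_d(E)$ be the generalized $d$-eigenspace of $\eu$ on it.

\begin{prop}\label{prop exact}
For every $K$-module $E$,
\[
\sum_d\dim\Sol_d(E)\,t^{-2d}=\sum_Or_O\,\varphi_O(t)\,\tr(t^{-h}\,|\,E).
\]
In particular, if $\Delta f^{s+1}=b(s)f^s$, then $\sum_{b(s)=0}t^{-2n(s+1)}=\sum_Or_O\varphi_O(t)$.
\end{prop}

We need two lemmas. In both, the rank of $M^E$ is taken over $\bC[f]$.

\begin{lemma}\label{lem vanishing}
Let $M$ be a holonomic $\tK$-equivariant $\cD$-module on $V$, with fiber $M_v$ at $v$. For large $N$ the rank of $M^{E\otimes\eta^N}$ is $\dim(M_v\otimes E)^A$.
\end{lemma}
\begin{proof}
For $M[\delta^{-1}]$ this holds for all $N$, since $\eta$ is trivial on $A$. Considering the kernel and cokernel of $M\to M[\delta^{-1}]$, it suffices to show that $M[f^{-1}]^{E\otimes\eta^N}=0$ for large $N$ when $M$ is supported on $\delta=0$.

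We work over $f\ne0$ and choose a $K$-stable good filtration. The module $\bigoplus_{N\ge0}\on{gr}M^{E\otimes\eta^N}$ is finitely generated over the graded ring of semi-invariant functions on the cotangent bundle that transform like powers of $\delta$. So it suffices to show that a function $P$ transforming like $\delta^N$, $N>0$, vanishes at every commuting pair $(x,y)$ with $f(x)\ne0$ and $\delta(x)=0$.

We may assume that $x=a+u$ with $0\ne a\in\fa$ and $u\in U$, so that $y\in\fl_{-1}^u$. Let $(u,h,u^-)$ be a triple in $\fl$, and let $\kappa$ be a positive integral multiple of the rational cocharacter $t\mapsto t^h\nu(t)^{-1}$. Then $\kappa$ fixes $x$. Its weights on $\fl_{-1}^u$ are nonnegative, and its weights on $U\cap\fl^{u^-}$ are negative.

The slice $x+(U\cap\fl^{u^-})$ meets $\Omega$, and $\kappa(t)$ contracts it to $x$ as $t\to\infty$. Since $\delta(x)=0$, we get $\delta\circ\kappa(t)=t^{-k}\delta$ with $k>0$. On the other hand $\kappa(t)(x,y)$ has a limit as $t\to0$. So $t^{-kN}P(x,y)$ stays bounded as $t\to0$, and $P(x,y)=0$.
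\end{proof}

We identify $\cD=\cD_V$ with $\cD_{V^*}$ by the Fourier transform, and write $\widehat M$ for the $\cD_V$-module $M$ viewed on $V^*$. If $M$ is equivariant, so is $\widehat M$, and $M=\widehat M\otimes\det V$ as representations. The generic rank of a complex on $V$ is the alternating sum of the generic ranks of its cohomology modules.

\begin{lemma}\label{lem rank}
Let $j:O\to V^*$ be a distinguished orbit, and let $M$ be the complex with $\widehat M=j_+\cO_O$. The generic rank of $M$ is $r_O$.
\end{lemma}
\begin{proof}
The cohomology modules of $M$ are admissible and $\tK$-equivariant. The complex $j_+\cO_O$ is the local cohomology along $O$, up to shift. So it is filtered, the graded pieces being the cohomology of the homogeneous bundles on $O$ with fibers $\on{Sym}^kY\otimes\det Y$. The stabilizer of $y$ in $\tK$ is the semidirect product of $A_O\times\lambda_O(\bG_m)$ and the unipotent group $\exp\fz$. By Frobenius reciprocity, the Euler characteristic of $M^E$, as a character of $\bG_m$, is
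\[
F_E(t)=\frac1{|A_O|}\sum_{g\in A_O\lambda_O(t)}\tr(g\,|\,E)\det(g\,|\,Y\oplus V)\,\frac{\det(1-g\,|\,\fz^*)}{\det(1-g\,|\,Y)} .
\]
Here we expand in increasing powers of $t$. As the $q_i$ are positive, only finitely many $k$ contribute to each power. By Lemmas~\ref{lem finite} and~\ref{lem vanishing}, for large $N$,
\[
\lim_{t\to1}(1-t^{2n})F_{E\otimes\eta^N}(t)=\frac1{|A|}\sum_{g\in A}\tr(g\,|\,M_v)\tr(g\,|\,E).
\]
Both sides are linear in the character of $E$. Replace it by a linear combination of characters that equals $1$ at the identity and vanishes to high order at the other elements of $A\cup A_O$. The left side becomes $2n\prod p_j/(|A_O|\prod q_i)$, and the right side becomes the generic rank divided by $|A|$. Finally, $|\Gamma|=2n|A|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop exact}]
Let $\fg_0$ map to $\cD$ by vector fields on $V$, let $\Delta$ act by zero on $E^*$, and form the Koszul complex
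\[
C=\cD\otimes^L_{U(\fg_0)[\Delta]}E^* .
\]
Its homology modules are $K$-equivariant, and their transforms are supported on the nilpotent cone $f^\vee=0$. As this cone has finitely many orbits, the transforms are regular holonomic. Since $\eu$ normalizes $\fg_0\oplus\bC\Delta$, right multiplication by $\eu$ induces an endomorphism of $C$. Let $C_d$ be the class, in the Grothendieck group, of its generalized $d$-eigenspace on homology.

Over $\Omega$ the symbols of $\fg_0$ and $\Delta$ form a regular sequence whose zero set is the zero section, because $f^\vee(df)\neq0$. So $C|_\Omega$ is a connection in degree zero, with solution space $\Sol(E)$. Thus $\dim\Sol_d(E)$ is the generic rank of $C_d$.

In the Grothendieck group we have $\widehat C_d=\sum j_+j^!\widehat C_d$, the sum being over all nilpotent orbits $j:O\to V^*$. The generic rank of the transform of a conic complex is an Euler integral of its function of stalk Euler characteristics over a half space~\cite[\S3.7, \S9.7]{KS}. For $j_+$ of a virtual local system, it is therefore the rank of that local system times the value for $j_+\cO_O$. By Lemma~\ref{lem rank} it remains to prove, for every nilpotent orbit, that
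\begin{equation}\label{costalk}
\sum_d\on{rank}(j^!\widehat C_d)\,t^{-2d}=\varphi_O(t)\tr(t^{-h}\,|\,E).
\end{equation}

The rank of $j^!\widehat C_d$ is $(-1)^{\dim Y}$ times the Euler characteristic of the derived fiber of $\widehat C_d$ at $y$. The derived fiber of $\widehat C$ is the Lie algebra homology
\[
H_*\big(\fg_0\oplus\bC\Delta,\ \mathfrak d\otimes\det V^*\otimes E^*\big),
\]
where $\mathfrak d$ is the space of distributions on $V^*$ supported at $y$. The factor $\det V^*$ accounts for the difference between the vector fields on $V$ and on $V^*$. The generator of $\on{Lie}\bG_m$ acts as minus the right multiplication by $2\eu$, so $C_d$ corresponds to the weight $-2d$.

Filter $\mathfrak d$ by the annihilators of the powers of the ideal of $O$. The graded pieces are the $\fg_0$-modules induced from the $\fz$-modules $\on{Sym}^kY$. By Shapiro's lemma their contributions to the $\fg_0$-homology are $H_*(\fz,\on{Sym}^kY\otimes\det V^*\otimes E^*)$. Since $h$ acts trivially on $\fg_0$-homology, the weights of $\bG_m$ are those of $\lambda_O$. Each weight occurs for only finitely many $k$. The element $\Delta$ has weight $-2n$, and $\det V^*=\det(\fg_0/\fz)\otimes\det Y$ has weight $\sum p_j+\sum q_i$. So the graded Euler characteristic of the fiber is
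\[
(1-t^{-2n})\;t^{\sum p_j+\sum q_i}\;\frac{\prod_j(1-t^{-p_j})}{\prod_i(1-t^{q_i})}\;\tr(t^{-h}\,|\,E).
\]
This equals $(-1)^{\dim\fz+1}\varphi_O(t)\tr(t^{-h}\,|\,E)$, which proves~\eqref{costalk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm formula}]
Formula~\eqref{costalk} for trivial $E$ shows that $\varphi_O$ is a Laurent polynomial. By Proposition~\ref{prop exact}, $\Sol_d(E)=0$ unless $2d\in\bZ$. If $e(\cE)>0$, then~\eqref{count} gives $b_d(\cE,E)>0$ for some $E$ and $d$. Trivializing $\cE$ near $v$ we get $\Sol_d(E)\ne0$, so $2d\in\bZ$ and $\cE$ is $\tK$-equivariant. In particular the roots of $R_\sigma$ lie in $\mu_{2n}$.

Let $2d\in\bZ$. We pull solutions back to the covering $\tK\to\Omega$ and decompose the regular representation of $\Gamma$. This gives
\[
\dim\Sol_d(E)=\sum_{\tau\in\on{Irr}\Gamma}\dim\tau\cdot b_d(\cE_\tau,E).
\]
Take $E=E_0\otimes\eta^N$ with $N$ large, sum over $d+n\bZ$, and let $\psi$ be the character of the $\tK$-module $E\otimes t^{-2d}$. By Proposition~\ref{prop exact},~\eqref{count} and~\eqref{frobenius},
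\[
\frac1{2n}\sum_O\sum_{t\in\mu_{2n}}r_O\varphi_O(t)\,\psi(\lambda_O(t)^{-1})
=\sum_{\tau}\frac{e(\cE_\tau)\dim\tau}{|\Gamma|}\sum_{\gamma\in\Gamma}\tr\tau(\gamma)\,\psi(\gamma).
\]
This identity involves the values of $\psi$ on a fixed finite set of semisimple classes of $\tK$. Finitely many characters of modules $E_0\otimes t^{-2d}$ span the functions on this set, and they still do so after multiplication by $\eta^N$. So the identity holds for every class function. Taking $\psi(g)=\tr\sigma(g^{-1})$ gives $e(\cE_\sigma)=e_0$. Finally, $\cE_\sigma\otimes\cL_c=\cE_{\sigma\otimes t^{-k}}$ for $c=e^{\pi\mathbf ik/n}$, so $e(\cE_\sigma\otimes\cL_c)=e_k$.
\end{proof}

\section{Rank 1 gradings: explicit calculations}

The data in~\eqref{formula} can be read off from the orbits in $V$. A nilpotent $x$ is distinguished when its stabilizer in $\tK$ has rank one. The $q_i$ are the weights of the coordinates on a transversal slice at $x$, normalized so that $f$ has weight $2n$, and the $p_j$ are the weights on $\fg_0^x$. The first two examples recover known results. The third is unstable.

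\subsection{The Coxeter case}
Here $f=\prod_iz_i^{n_i}$, where the $n_i$ are the labels of the affine diagram. The distinguished orbits are the open orbits $O_i$ in the coordinate hyperplanes. For $O_i$ there are no $p_j$, and we have $q=2n/n_i$, $|A_{O_i}|=n_i|A|$ and $r_{O_i}=1$. For trivial $\sigma$ we get $R(x)=\prod_i(x^{n_i}-1)$, as in~\cite{VX1}.

\subsection{Type $G_2$, $m=3$}
An element of $V$ is a scalar $z$ together with a binary cubic form. We have $f=z^2\cdot\on{disc}$, $n=6$ and $|\Gamma|=36$. The distinguished orbits are as follows.
\[
\begin{array}{l|c|c|c|c|c}
&q_i&p_j&|A_O|&r_O&\varphi_O\\\hline
z\ne0,\text{ double root}&12&-&1&3&1\\
z=0,\text{ distinct roots}&6&-&6&1&1+t^{-6}\\
z\ne0,\text{ triple root}&4,6&2&3&1&t^{-2}-1+t^2
\end{array}
\]
For trivial $\sigma$ the sum~\eqref{formula} is $3+t^6+t^2+t^{-2}$, so $R(x)=(x-1)^3(x^3+1)$. For the rank two local system defined by the roots of the cubic, the three orbits contribute $3$, $2$ and $1$ times $(1+t^6)/2$, so $R(x)=(x^2-1)^3$. Both polynomials agree with~\cite{X2}.

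\subsection{Type ${}^2E_6$, $m=10$}
Take the Kac coordinates $(1,1,0,1,0)$, where deleting the first node leaves $F_4$. An element of $V$ consists of a scalar $z$, a vector $w\in\bC^2$ and a pair $(Q_1,Q_2)$ of binary quadratic forms. The group $\tK$ acts through $GL_1\times GL_2\times GL_2$. Let $J$ be the Jacobian of $Q_1$ and $Q_2$, again a quadratic form, and let $D$ be its discriminant. Then $f=zJ(w)$, $n=5$, $|A|=2$ and $|\Gamma|=20$.

The locus $f\ne0$ consists of two $\tK$-orbits, $\Omega$ and the divisor $D=0$. So $\dim U=1$ and the grading is not stable. The distinguished orbits are listed below. In the last three $z$ and $w$ are nonzero, and the last column gives the weight of $D$.
\[
\begin{array}{l|c|c|c|c|c|c}
&q_i&p_j&|A_O|&r_O&\varphi_O&D\\\hline
z=0,\ DJ(w)\ne0&10&-&2&1&1&0\\
D\ne0,\ J(w)=0&10&-&1&2&1&0\\
J\ne0,\ D=J(w)=0&10,5&5&2&1&t^5&10\\
Q_2=0,\ \on{disc}(Q_1)Q_1(w)\ne0&10,10&10&2&1&t^{10}&20
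\end{array}
\]
Up to twists, the irreducible local systems are the trivial one and $D^{1/2}$. The sums~\eqref{formula} are $4+t^5$ and $5$, so
\[
R_{\on{triv}}(x)=(x-1)^4(x+1),\qquad R_{D^{1/2}}(x)=(x-1)^5 .
\]
There are thus exactly three character sheaves of full support. The local system $D^{1/2}$ has nontrivial monodromy on the line $U$, so it gives a nil-supercuspidal datum, while the trivial one does not. By Corollary~\ref{cor cuspidal} below, $\IC(\Omega,D^{1/2})$ is the only cuspidal character sheaf for this grading.

\section{Full support character sheaves}

In this section $G$ is almost simple and simply connected, and $\theta$ is any automorphism of finite order. The group $\tB=\pi_1^K(\fg_1^\circ)$ maps onto $\pi_1(\fa^\circ/W)$ with finite kernel. For a wall $H$, let $I_H\subset\bC[\tB_H]$ be the annihilator of the finite dimensional representation
\[
\bigoplus_{\cE\in\on{Irr}\tB_H}\cE\otimes J_{e(\cE)} .
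\]
Using~\eqref{local braid}, we define the Hecke algebra of the grading by
\[
\cH=\bC[\tB]\big/\langle I_H\mid H\text{ a wall}\rangle .
\]
The ideal $I_H$ is determined by the polynomials $R_\cE$. For example, let $\cE$ have rank one and let $T\in\tB_H$ be an element of degree one acting trivially on $\cE$. Then $I_H$ imposes the usual Hecke relation $R_\cE(T)=0$ on the vectors on which $\ker(\deg)$ acts through $\cE$.

\begin{theorem}\label{thm main}
{\rm (i)} Let $\cE$ be a $K$-equivariant local system on $\fg_1^\circ$. Then $\IC(\fg_1^\circ,\cE)$ has nilpotent singular support if and only if $\cE$ is an $\cH$-module. The map $\cE\mapsto\IC(\fg_1^\circ,\cE)$ is a bijection from the finite dimensional simple $\cH$-modules to the character sheaves of full support on $\fg_1$.

{\rm (ii)} Let $H$ be a wall and $\cE$ an irreducible local system on $\Omega_H$. Let $V'_H$ be obtained from $V_H$ as in subsection~\ref{ssec torus}, and write an irreducible constituent of $\cE|_{\Omega'_H}$ as $\cE_\sigma\otimes\cL'_c$. Then, up to a nonzero constant,
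\[
R_\cE(x)=R_\sigma(c\,x^{n/n'}),
\]
where $n$ and $n'$ are the degrees of the basic invariants of $V_H$ and $V_H'$, and $R_\sigma$ is given by formula~\eqref{formula} for $V'_H$.
\end{theorem}
\begin{proof}
By subsection~\ref{ssec rank one}, every admissible representation of $\tB_H$ is killed by $I_H$. Conversely, $\bC[\tB_H]/I_H$ embeds in a finite sum of admissible representations, so all its finite dimensional modules are admissible. Part (i) now follows from Theorem~\ref{thm codim one}. Part (ii) follows from Theorem~\ref{thm torus} and from Theorem~\ref{thm formula}, which applies by Proposition~\ref{prop Z}.
\end{proof}

\begin{remark}
If the generic element of $\fg_1$ is semisimple, then each $V'_H$ is a stable grading. In that case the polynomials $R_\sigma$ can also be taken from~\cite{VX1,X2}.
\end{remark}

Suppose now that $\dim\fg_1-\dim\fg_0=\dim\fa>0$. By~\cite[Corollary 1.2]{LVX} all cuspidal character sheaves have full support. A nil-supercuspidal datum is then an irreducible equivariant local system $\chi$ on a $K$-orbit $X\subset\fg_1^\circ$ whose restriction to $U^\circ$ extends to a sum of cuspidal character sheaves on $U$. Such a $\chi$ is clean.

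We recall the following from Theorem B and the adjunction formula of~\cite{LTVX}. The transform $\mathcal P_\chi^\dag$ of the nearby cycle sheaf of $\chi$ has the form $\IC(\fg_1^\circ,\cM_\chi)$ and is injective among admissible perverse sheaves. For every character sheaf $\cA$,
\[
\dim\on{Hom}(\cA,\mathcal P_\chi^\dag)=\dim\on{Hom}(\cA,\IC(X,\chi)[\dim\fa]).
\]
The cuspidal character sheaves are the simple subsheaves of the $\mathcal P^\dag_\chi$.

\begin{corollary}\label{cor cuspidal}
Suppose that $\dim\fg_1-\dim\fg_0=\dim\fa>0$. Then $\cM_\chi$ is the injective hull, among finite dimensional $\cH$-modules, of
\[
\bigoplus_{\cE}\on{Hom}(\cE|_X,\chi)\otimes\cE,
\]
where $\cE$ runs over the finite dimensional simple $\cH$-modules. The cuspidal character sheaves are the $\IC(\fg_1^\circ,\cE)$ for those $\cE$ whose restriction to $X$ contains a nil-supercuspidal $\chi$.
\end{corollary}
\begin{proof}
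IC extension is fully faithful and preserves injections. So by Theorem~\ref{thm main}, $\cM_\chi$ is an injective object among finite dimensional $\cH$-modules. As $\chi$ is clean, the adjunction formula says that $\cE$ occurs in its socle with multiplicity $\dim\on{Hom}(\cE|_X,\chi)$. Both claims follow.
\end{proof}

\begin{remark}\label{rem limits}
Cuspidal character sheaves exist only if $\dim\fg_1\ge\dim\fg_0$. When equality holds they have nilpotent support and are classified in~\cite{LVX}. This leaves the gradings with $0<\dim\fg_1-\dim\fg_0<\dim\fa$, whose cuspidal character sheaves have neither full nor nilpotent support. Our proof of Proposition~\ref{prop exact} computes generic ranks, so it gives no formula for these sheaves.
\end{remark}

\end{document}
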